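# Selection of pattern-forming fronts in the Swift–Hohenberg equation: a proof of the Dee–Langer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the marginal stability conjecture for the cubic Swift–Hohenberg equation, for every positive value of the bifurcation parameter and in dimensions $d\le3$. For generic localized data, of any size, the solution converges near its leading edge to a unique modulated front. The front moves at the linear spreading speed, with a logarithmic delay. It leaves behind rolls parallel to the front, with exactly the wavenumber predicted by Dee and Langer in 1983. The genericity condition cannot be removed.

## 1. Introduction

### 1.1 The problem and previous results

Bénard observed that convection patterns grow behind radial fronts. Hilder and Jansen [HJ1] modelled this by constructing planar modulated fronts, with a continuum of speeds and several possible patterns. This leaves the question they raise in [HJ2, §1.2]: which front does a localized disturbance actually produce? They note that no rigorous framework is available for such non-steady fronts, even in one dimension.

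We answer the question for the standard model of a Turing instability,
$$u_t=\mathcal Lu-u^3,\qquad \mathcal L=\mu-(1+\Delta)^2,\qquad x\in\mathbb R^d,\quad d\le3,\quad\mu>0.\tag{1.1}$$
Define $\eta>0$ by $\mu=4\eta^2+24\eta^4$, and set
$$q=\sqrt{1+3\eta^2},\qquad c=8\eta(1+4\eta^2),\qquad\omega=8\eta q^3,\qquad k_*=\omega/c.$$
Dee and Langer [DL] predicted that localized data spread with speed $c$ and create a pattern of wavenumber $k_*$. In the plane, Holzer and Scheel [HS] conjectured that the leading edge creates stripes parallel to the front. The best previous results are as follows.

- For small $\mu$, modulated fronts exist [CE1, EW], also in two dimensions [DSSS, HJ2]. In one dimension, fronts faster than $c$ are locally stable [ES].
- In one dimension, steep data spread no faster than $c$ [CE2]. See also [EvSS], where the logarithmic corrections are derived formally.
- Without a comparison principle, selection is known for open sets of data close to a front in two cases: pulled fronts with a constant wake [AS], and pushed pattern-forming fronts in the FitzHugh–Nagumo system [ACR]. Pulled pattern-forming fronts in that system are known to be stable [ACRS]. All these fronts are steady in a moving frame.

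The review [AHS, §1.2] records that neither stability nor selection of the critical front of (1.1) is known. To our knowledge, the theorems below are the first selection results for a pulled pattern-forming front. They require no smallness, no closeness to a front and no spectral hypothesis.

### 1.2 Results

**Theorem 1 (the critical front).** Let $d=1$ and $\xi=x-ct$. There is exactly one bounded solution $U$ of (1.1) on $\mathbb R\times\mathbb R$ such that
$$e^{\eta\xi}U(t,x)-\xi_+\cos(q\xi+\omega t)\quad\text{is bounded.}$$
It has the form $U=\Phi(x-ct,k_*x)$ with $\Phi(\xi,\varphi+\pi)=-\Phi(\xi,\varphi)$. There are $\gamma>0$ and a stationary solution $p(k_*x)$ of minimal period $2\pi/k_*$ such that
$$|\Phi(\xi,\varphi)-p(\varphi)|\le Ce^{\gamma\xi}.$$

We label the space-time translates of $U$ by $\beta\in\mathbb C\setminus\{0\}$:
$$U_\beta(t,x)=\Phi\big(x-ct-\xi_\beta,\ k_*x+\arg\beta+(q-k_*)\xi_\beta\big),\qquad \xi_\beta=\eta^{-1}\log|\beta|.$$
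We also put $U_0=0$. For a unit vector $e$, define the Fréchet spaces
$$\mathcal X_e=\{u_0\in L^\infty:\langle x\rangle^ne^{\eta x\cdot e}u_0\in L^\infty\ \forall n\},\qquad\mathcal X=\{u_0:\langle x\rangle^ne^{\eta|x|}u_0\in L^\infty\ \forall n\}.$$
Bounded compactly supported functions are dense in $\mathcal X$. For $d=1$, the space $\mathcal X_{+1}$ contains all bounded data vanishing on a right half-line. Finally, let
$$m(t)=ct-\frac{d+2}{2\eta}\log t,\qquad D_1=4q^2+12i\eta q,\qquad D_2=4\eta^2+4i\eta q,$$
and $\Gamma=2(4\pi)^{-d/2}D_1^{-3/2}D_2^{-(d-1)/2}$, with principal branches.

**Theorem 2 (convergence).** For every $u_0\in\mathcal X_e$, the limit
$$a(u_0,e)=\lim_{t\to\infty}e^{-i\omega t}\int(x\cdot e-ct)\,e^{(\eta-iq)(x\cdot e-ct)}u(t,x)\,dx$$
exists. With $\beta(t)=\Gamma\,a(u_0,e)\,t^{-(d+2)/2}$, we have for $t\ge2$
$$\sup_{r\ge m(t)-\frac{\log t}{70\eta}}\big|u(t,re)-U_{\beta(t)}(t,r)\big|\le Ct^{-1/70}.\tag{1.2}$$
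If $u_0\in\mathcal X$, then $C$ is independent of $e$. The map $a(\cdot,e)$ is continuous on $\mathcal X_e$, and $a$ is continuous on $\mathcal X\times S^{d-1}$.

**Theorem 3 (the amplitude is generically nonzero).**

(a) For each $e$, the set $\{a(\cdot,e)\ne0\}$ is open and dense in $\mathcal X_e$ and in $\mathcal X$. For $u_0$ in a dense $G_\delta$ subset of $\mathcal X$, we have $a(u_0,e)\neq0$ on an open set of directions of full measure.

(b) Let $\phi\in\mathcal X_e$ and $\tilde\phi(e)=\int e^{(\eta-iq)x\cdot e}\phi\,dx$. As $\delta\downarrow0$,
$$a(\delta\phi,e)=\eta^{-1}\delta\log(1/\delta)\,\big(\tilde\phi(e)+o(1)\big),$$
uniformly in $e$ if $\phi\in\mathcal X$. For example, small multiples of a Gaussian have $a\ne0$ in every direction.

(c) Let $d=2$ and $n\in\mathbb Z$. For a nonempty open set of $u_0\in\mathcal X$, the function $a(u_0,\cdot)$ has no zero and has winding number $n$.

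(d) For each $e$ there is a nonzero $u_0\in C_c^\infty$ with $a(u_0,e)=0$.

When $a(u_0,e)\ne0$, we have $ct+\xi_{\beta(t)}=m(t)+\eta^{-1}\log|\Gamma a|$. Theorems 1 and 2 then give the three selection laws.

- **Speed.** For $0<h<\max|p|$, $\ \sup\{r:|u(t,re)|\ge h\}=m(t)+O(1)$.
- **Wavenumber.** On an interval behind the front whose length tends to infinity, $u(t,re)$ is within $o(1)$ of a translate of $p(k_*r)$.
- **Orientation.** If $u_0\in\mathcal X$, continuity in $e$ gives $u(t,m(t)e+x)-U_{\beta(t)}(t,m(t)+x\cdot e)\to0$, locally uniformly in $x\in\mathbb R^d$.

In case (c), the expanding front lays down a target pattern if $n=0$ and an $|n|$-armed spiral otherwise. By (d) and (1.2), the law $m(t)+O(1)$ fails for some nonzero data.

We make no claim about the far wake, where secondary instabilities may occur. The proof uses the monotonicity of $u^3$. It does not cover quadratic nonlinearities or the thin-film system of [HJ1].

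### 1.3 Method

Weighted $L^2$ estimates give upper bounds on the speed [CE2, EvSS]. With the critical weight, the same estimate makes the flow a contraction for *differences* of solutions. Since $u$ is bounded, the weighted solution is exponentially small behind the front, so that region acts as an absorbing wall.

The main step, Lemma 3.1, is a large-scale boundary regularity estimate at this wall. It is uniform over nonnegative potentials, so it needs no information about the solution inside the front. This estimate replaces both the maximum principle and spectral theory.

Its proof uses the compactness method of Avellaneda and Lin [AL]. The matching of a Dirichlet heat profile to a front follows the picture known for Fisher–KPP [B, HNRR, RRR].

## 2. Energy estimates

We write $\|\cdot\|$ for the $L^2$ norm. We use two standard facts of linear parabolic theory [E], both for $\mathcal L$ and for the operator $A$ below.

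**(P1)** For $0<t\le1$, the semigroup kernel is bounded by $Ct^{-d/4}\exp(-|x|^{4/3}/Ct^{1/3})$. Hence linear equations with bounded potentials are well posed in $L^2$ and $L^\infty$, with polynomial or exponential weights.

**(P2)** If $w$ solves such a homogeneous equation on $Q=(t-\varrho^4,t]\times B_\varrho(x)$, then $|w(t,x)|+|\nabla w(t,x)|\le C\|w\|_{L^2(Q)}$. The constant depends on $\varrho$ and on the bound for the potential. If all derivatives of the potential are bounded, the same holds for all derivatives of $w$.

**Lemma 2.1.** Let $u_0\in L^\infty$ and $0\le\epsilon\le1$, and let $f$ be bounded with all its derivatives. The solution of $u_t=\mathcal Lu-u^3-\epsilon u+f$ is global, and $|u|$ is bounded in terms of $\|u_0\|_\infty$ and $\|f\|_\infty$.

*Proof.* Let $\rho=e^{-\langle x-x_0\rangle}$ and $N=\|\rho u\|^2$. Gårding's inequality for $\rho\mathcal L\rho^{-1}$, together with $N^2\le C\int\rho^2u^4$, gives $N'\le C+CN-N^2/C$. So $N$ is bounded uniformly in $t$ and $x_0$. In particular, $\|u^3\|_{L^1(B_1(x_0))}\le C\|u\|_\infty$. By (P1), for $0<t\le1$,
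$$\|u(s+t)\|_\infty\le C\min\{\|u(s)\|_\infty,t^{-d/4}\}+C+C\int_0^t(t-\tau)^{-d/4}\|u(s+\tau)\|_\infty\,d\tau.$$
Since $d<4$, the singular Gronwall inequality applies. Use the first entry of the minimum for $s=0$, and the second with $t=1$ for all $s\geq0$. ∎

By parabolic regularity, all derivatives of $u$ are then bounded for $t\ge1$.

### The weighted frame

By rotation, take $e=e_1$. Put
$$\xi=x_1-ct,\qquad y=(x_2,\dots,x_d),\qquad z=(\xi,y),\qquad\theta=q\xi+\omega t.$$
The function $v(t,z)=e^{\eta\xi}u$ solves $v_t=Av-u^2v$, where $A=e^{\eta\xi}(\mathcal L+c\partial_\xi)e^{-\eta\xi}$. Expanding gives
$$A=-(\Delta+q^2)^2+4\eta^2\Delta_y+4\eta\,\partial_\xi(\Delta+3q^2).\tag{2.1}$$
For $k=(k_1,k')$, its symbol is
$$\hat A(k)=-\sigma(k)+4i\eta k_1(3q^2-|k|^2),\qquad\sigma(k)=(|k|^2-q^2)^2+4\eta^2|k'|^2.$$
Thus $\hat A(\pm qe_1)=\pm i\omega$ and $\nabla\hat A(\pm qe_1)=0$. Taylor expansion at $qe_1$ gives
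$$(\partial_t-A)(e^{i\theta}Y)=e^{i\theta}(\partial_t-\mathcal B-\mathcal B')Y,\qquad\mathcal B=D_1\partial_\xi^2+D_2\Delta_y,\tag{2.2}$$
where $\mathcal B'$ has constant coefficients and only terms of orders three and four.

Since $\sigma(k)\asymp|k-qe_1|^2|k+qe_1|^2$, every polynomial $Q$ of degree at most $j$ that vanishes at $\pm qe_1$ satisfies
$$|Q(k)|\le C\sigma(k)^{1/2}\langle k\rangle^{j-2}.\tag{2.3}$$

For real $W$, define the dissipation and the complex envelope by
$$\mathcal D(W)=-\langle AW,W\rangle=\|(\Delta+q^2)W\|^2+4\eta^2\|\nabla_yW\|^2,\qquad Z[W]=e^{-i\theta}\big(W-\tfrac iqW_\xi\big).$$
Apply (2.3) to $(k-qe_1)(1+k_1/q)$. This gives the middle statement in
$$W=\operatorname{Re}(e^{i\theta}Z[W]),\qquad\|\nabla Z[W]\|^2\le C\mathcal D(W),\qquad\|W\|_{H^2}^2\le C\big(\|W\|^2+\mathcal D(W)\big),\tag{2.4}$$
and the other two are immediate.

We study real solutions of
$$w_t=Aw-Vw+g,\qquad V\ge0\text{ bounded and measurable}.\tag{2.5}$$
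The difference of two weighted solutions of (1.1) satisfies (2.5) with $g=0$ and $V=u_1^2+u_1u_2+u_2^2$. All our solutions satisfy $\langle z\rangle^{-n}w\in C_tL^2\cap L^2_tH^2$ for some $n$, locally in time. For $L^2$ solutions with $g=0$,
$$\tfrac12\tfrac d{dt}\|w\|^2+\mathcal D(w)+\int Vw^2=0.\tag{2.6}$$

Apply this to $v$ with $u_0\in\mathcal X_e$. By (P1), (P2) and Lemma 2.1, we obtain
$$|u|\le K\min(1,e^{-\eta\xi})\qquad(t\ge0),\tag{2.7}$$
where $K$ depends only on $\|u_0\|_\infty$ and $\|v(0)\|_{L^2\cap L^\infty}$.

**Lemma 2.2.** Let $R\ge1$, and let $\rho$ be a translate of $\langle z/R\rangle^n$ or of $\rho_R=e^{-\langle z/R\rangle}$. If $w$ solves (2.5) and $W=\rho w$ is initially in $L^2$, then
$$\tfrac d{dt}\|W\|^2+\mathcal D(W)+2\int VW^2\le CR^{-2}\|W\|^2+2\|\rho g\|\|W\|.$$

*Proof.* By Leibniz's rule, $\rho A\rho^{-1}=A+\sum_{1\le|j|\le4}h_jA^{(j)}$. Here $A^{(j)}$ has symbol $(-i\partial_k)^j\hat A$, and $|h_j|+|\nabla h_j|\le CR^{-|j|}$.

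The terms with $|j|\ge2$ contribute at most $CR^{-2}\|W\|_{H^2}\|W\|$ to the energy identity. For $|j|=1$ the symbol vanishes at $\pm qe_1$, so (2.3) gives $\|A^{(j)}W\|_{H^{-1}}\le C\mathcal D(W)^{1/2}$. These terms contribute at most
$$CR^{-1}\mathcal D^{1/2}\|W\|_{H^1}\le CR^{-1}\big(\mathcal D^{1/2}\|W\|+\mathcal D^{3/4}\|W\|^{1/2}\big).$$
Conclude by (2.4) and Young's inequality. ∎

## 3. Regularity at a wall

Call $V\ge0$ a *wall of width* $\ell\ge1$ if $V=0$ for $\xi\ge\ell$ and $V\ge1$ for $\xi\le-\ell$. Define
$$[w]_R^2=R^{-d-2}\int_{-R^2}^0\int\rho_R^2w^2\,dz\,dt.$$

**Lemma 3.1.** For $0<\alpha<1$ there is a constant $C$, independent of $V$ and $\ell$, with the following property. Let $w$ solve (2.5) on $(-R^2,0]\times\mathbb R^d$, where $V$ is a wall of width $\ell$. Then for $\ell\le r\le R/2$,
$$\sup_{-r^2\le t\le0}\|w(t)\|_{L^2(B_r)}\le Cr^{d/2}(r/R)^\alpha\big([w]_R+R^2\|g\|_\infty\big).$$
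The same holds with $A^*$ in place of $A$.

*Proof.* The argument uses only (2.1), with $q>0$, $\eta\ne0$ and $\omega=8\eta q^3$. Since $A^*$ is obtained by changing the sign of $\eta$, it suffices to treat $A$.

Let $W=\rho_Rw$. Choose a time in $(-R^2,-R^2/2)$ at which $\|W\|^2\le2R^d[w]_R^2$, and integrate Lemma 2.2 from that time. This gives
$$\sup_{-R^2/2\le t\le0}\|W\|^2+\int_{-R^2/2}^0\Big(\mathcal D(W)+\int VW^2\Big)dt\le CR^d\big([w]_R+R^2\|g\|_\infty\big)^2.\tag{3.1}$$

*Claim.* There are $\lambda,\epsilon_0\in(0,\frac14)$ such that
$$\ell\le\epsilon_0R,\quad[w]_R\le1,\quad R^2\|g\|_\infty\le\epsilon_0\qquad\Longrightarrow\qquad[w]_{\lambda R}\le\lambda^\alpha.$$

Consider any sequence of solutions with $[w_n]_{R_n}\le1$, $\ell_n/R_n\to0$ and $R_n^2\|g_n\|_\infty\to0$. In particular $R_n\to\infty$. Use the variables $\tau=t/R_n^2\in I=(-\frac12,0)$ and $X=z/R_n$, and set
$$Y_n=e^{-i\theta}w_n,\qquad Z_n=\rho_{R_n}^{-1}Z[\rho_{R_n}w_n].$$
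By (2.4) and (3.1), $Z_n$ is bounded in $L^2(I;H^1(B_1))$ by a constant that does not depend on the sequence.

We have $2Y_n=Z_n+e^{-2i\theta}\bar Z_n$ and $\partial_{X_1}\theta=qR_n$. Integration by parts therefore gives, for $\psi\in C_c^\infty(B_1)$,
$$\int(2Y_n-Z_n)\psi\,dX\to0\quad\text{in }L^2(I).\tag{3.2}$$
If $\psi$ is supported in $\{X_1<0\}$, the potential term in (3.1) shows that $\int Y_n\psi\to0$ in $L^2(I)$. If $\psi$ is supported in $\{X_1>0\}$, then $V_n=0$ on its support for large $n$, and (2.2) gives
$$\frac d{d\tau}\int Y_n\psi\,dX=\int Y_n\,\mathcal B\psi\,dX+o(1)\quad\text{in }L^2(I).\tag{3.3}$$
So in this case $\int Y_n\psi$ is bounded in $H^1(I)$.

In both cases, (3.2) shows that $\int Z_n\psi$ is precompact in $L^2(I)$. These test functions span a dense subspace of $L^2(B_1)$, so precompactness holds for every $\psi\in L^2(B_1)$. Expand $Z_n$ in the Neumann eigenfunctions of $B_1$. Each coefficient is precompact, and the $H^1$ bound makes the tails uniformly small. Hence a subsequence converges strongly in $L^2(I\times B_1)$ to some $Z\in L^2(I;H^1(B_1))$.

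The limit vanishes for $X_1<0$, so it has zero trace on $\{X_1=0\}$. By (3.3), it solves $Z_\tau=\mathcal BZ$ for $X_1>0$. Its odd reflection is thus a weak solution in $I\times B_1$. This is a constant-coefficient parabolic equation, because $\operatorname{Re}D_1,\operatorname{Re}D_2>0$. Interior regularity gives
$$|Z|\le C|X_1|\quad\text{on }(-\tfrac14,0)\times B_{1/2}.$$

Now
$$[w_n]_{\lambda R_n}^2=\lambda^{-d-2}\int_{-\lambda^2}^0\int e^{-2\langle X/\lambda\rangle}w_n^2\,dX\,d\tau.$$
On $B_{1/2}$, use $|w_n|\le|Z_n|$ and strong convergence. Outside $B_{1/2}$, use $e^{-2\langle X/\lambda\rangle}\le C\lambda^{d+4}e^{-2\langle X\rangle}$ and $[w_n]_{R_n}\le1$. Along the subsequence we obtain
$$\limsup\,[w_n]^2_{\lambda R_n}\le C_1\lambda^2,$$
with $C_1$ independent of $\lambda$ and of the sequence. Fix $\lambda$ with $C_1\lambda^2<\lambda^{2\alpha}$. The claim follows by contradiction.

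To finish, let $N(r)=\max([w]_r,\epsilon_0^{-1}r^2\|g\|_\infty)$. By linearity, the claim gives $N(\lambda r)\le\lambda^\alpha N(r)$ for $\ell/\epsilon_0\le r\le R$. Also $N(r)\le(r'/r)^{(d+2)/2}N(r')$ for $r\le r'$. Iteration yields $N(r)\le C(r/R)^\alpha N(R)$ for $\ell\le r\le R$. Now apply (3.1) at scale $2r$. ∎

Our potentials need not be bounded below on the left. Instead, the solution is small there:
$$w_t=Aw-Vw,\qquad0\le V\le K\min(1,e^{-3\eta\xi/2}),\qquad|w|\le Me^{\eta\xi}.\tag{3.4}$$
For any $\ell\ge1$, such a $w$ solves (2.5) with the wall and forcing
$$\tilde V=V1_{\xi<\ell}+1_{\xi\le-\ell},\qquad g=(\tilde V-V)w,\qquad\|g\|_\infty\le(1+K)Me^{-\eta\ell/2}.\tag{3.5}$$
Apply Lemma 3.1 with $r=|\xi|+\ell$, and then (P2). For $|\xi|+\ell\le R/2$ we obtain
$$|w(0,\xi,0)|\le C_{\alpha,K}\,(|\xi|+\ell)^{d/2+\alpha}R^{-\alpha}\big([w]_R+R^2Me^{-\eta\ell/2}\big).\tag{3.6}$$
This estimate may be translated in $t$ and in $y$.

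## 4. Decay

Put $\nu=(d+2)/4$. Given $L\ge1$, let $\Lambda=t+L^2$. We write $F\prec G$ if $F\le C_\epsilon\Lambda^\epsilon G$ for every $\epsilon>0$. A quantity is *negligible* if it is $O(\Lambda^{-N})$ for every $N$. The constants do not depend on $t$, $z$ or $L$. We need $L>1$ only in Section 7.

**Proposition 4.1.** Let (3.4) hold for $t\ge0$ with $M=KL^K$. Suppose that $\|w(0)\|\le K$ and that $\|\langle z/L\rangle^nw(0)\|\le K_nL^K$ for all $n$. Put $E=(L^2/\Lambda)^\nu$. Then, for every $n$:

(a) $\|\langle z/\sqrt\Lambda\rangle^nw(t)\|\prec E$ for $t\ge0$;

(b) $|w(t,z)|\prec\langle\xi\rangle^{2\nu}t^{-\nu}E$ for $t\ge2$;

(c) $\int\langle\xi\rangle\langle z/\sqrt\Lambda\rangle|Vw|\,dz\prec\Lambda^{(d-1)/2}t^{-\nu}E$ for $t\ge2$.

The constants depend on $w$ and $V$ only through $K$ and the $K_n$.

*Proof.* Fix $t$ and a small $\epsilon>0$, and take $\ell=\Lambda^\epsilon$ and $\alpha=1-\epsilon$. Since $E\ge\Lambda^{-\nu}$, negligible errors can be absorbed. Lemma 2.2 gives
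$$\sup_{0\le s\le t}\|\langle z/\sqrt\Lambda\rangle^nw(s)\|\le C_nL^K.\tag{4.1}$$

(a) The forcing $g$ in (3.5) is negligible in $L^\infty$, and it is polynomially bounded in $L^1$ by (4.1). So it is negligible in $L^2$.

The evolution operators of $A-\tilde V$ are contractions on $L^2$. Let $S$ be the one from time $0$ to time $t$, and let $r=\ell L$. The part of $w(0)$ outside $B_r$ is negligible. Duhamel's formula then shows that $w(t)-S1_{B_r}w(0)$ is negligible in $L^2$.

The adjoint $S^*$ is the evolution operator of $A^*$ with the time-reversed wall. For an adjoint solution with datum $h$, the quantity $[\,\cdot\,]_{\sqrt t}$ is at most $t^{-d/4}\|h\|$. Lemma 3.1 therefore gives
$$\|S1_{B_r}\|=\|1_{B_r}S^*\|\le C\min(1,r/\sqrt t)^{d/2+\alpha},$$
the case $r>\sqrt t/2$ being trivial. This proves (a) for $n=0$. For general $n$, split at $|z|=\ell\sqrt\Lambda$. The outer part is negligible by (4.1).

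(b) Let $R=\sqrt{t/2}$. If $|\xi|+\ell\le R/2$, apply (3.6) centred at $(t,0,y)$. By (2.6) and (a), $[w]_R\le R^{-d/2}\|w(t/2)\|\prec R^{-d/2}E$, which gives (b). Otherwise $1\le C(\ell\langle\xi\rangle)^{2\nu}t^{-\nu}$, and it suffices to use $|w(t,z)|\le C\|w(t/2)\|$, which follows from (P2) and (2.6).

(c) The region $|z|\ge\ell\sqrt\Lambda$ contributes a negligible amount by (4.1). So does the remaining part of $\{|\xi|\ge\ell\}$, by (3.4). What is left has volume at most $C\ell^d\Lambda^{(d-1)/2}$, and there we use (b). ∎

## 5. The critical front: proof of Theorem 1

In this section $d=1$.

### Existence

Let $\chi$ be smooth, with $\chi=0$ for $\xi\le0$ and $\chi=1$ for $\xi\ge1$. Put
$$v^0=\chi(\xi)\,\xi\cos\theta,\qquad u^0=e^{-\eta\xi}v^0,\qquad\tau_0=\pi/\omega.$$
By (2.2), $(A-\partial_t)v^0$ is supported in $0\le\xi\le1$. Hence $f=(A-\partial_t)v^0-(u^0)^2v^0$ satisfies $|f|\le Ce^{-\eta|\xi|}$.

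For $0<\epsilon\le1$, solve
$$u_t=\mathcal Lu-u^3-\epsilon(u-u^0),\qquad u(0)=u^0(0).$$
By Lemma 2.1, $u$ and its derivatives are bounded for $t\ge1$, uniformly in $\epsilon$. The function $w=e^{\eta\xi}(u-u^0)$ lies in $L^2$ and solves
$$w_t=Aw-(V+\epsilon)w+f,\qquad V=u^2+uu^0+(u^0)^2\ge\tfrac34(u^0)^2.$$

In the moving frame, the equation for $u$ is invariant under $u(t)\mapsto-u(t+\tau_0)$. Applying (2.6) to the difference of these two solutions gives $\|w(t+\tau_0)+w(t)\|\le Ce^{-\epsilon t}$. So $(-1)^nw(t+n\tau_0)$ converges in $L^2$, locally uniformly in $t$. The limit $w_\epsilon$ is an entire solution with $w_\epsilon(t+\tau_0)=-w_\epsilon(t)$, and the corresponding $u_\epsilon$ obeys the same uniform bounds.

Let $N(t)^2=\mathcal D(w_\epsilon)+\frac34\|u^0w_\epsilon\|^2$. The energy identity gives
$$\int_0^{\tau_0}N^2\,dt\le\int_0^{\tau_0}\!\!\int fw_\epsilon\,d\xi\,dt.\tag{5.1}$$
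By (2.4), $Z=Z[w_\epsilon]$ satisfies $|Z(\xi)-Z(1)|\le C|\xi-1|^{1/2}N$. By compactness in $t$ modulo $\tau_0$ and in $\arg b$,
$$\|u^0\operatorname{Re}(be^{i\theta})\|_{L^2(1,2)}\ge|b|/C\qquad\text{for all }b\in\mathbb C\text{ and all }t.$$
Taking $b=Z(1)$ gives $|Z(1)|\le CN$, and so $|w_\epsilon|\le C\langle\xi\rangle^{1/2}N$. Then (5.1) gives $\int_0^{\tau_0}N^2\le C$, uniformly in $\epsilon$.

Let $\epsilon\to0$ along a subsequence. We obtain an entire solution $U$ of (1.1), bounded with all its derivatives. The function $w=e^{\eta\xi}U-v^0$ satisfies
$$w(t+\tau_0,\xi)=-w(t,\xi),\qquad\int_0^{\tau_0}w(t,\xi)^2\,dt\le C\langle\xi\rangle.\tag{5.2}$$
Define $\Phi$ by $U(t,x)=\Phi(x-ct,k_*x)$. Since $k_*c\tau_0=\pi$, we have $\Phi(\xi,\varphi+\pi)=-\Phi(\xi,\varphi)$.

It remains to show that $w$ is bounded. By (5.2) and (P2), $e^{\eta\xi}U$ and its derivatives grow at most linearly. So
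$$h=(\partial_t-A)w=(A-\partial_t)v^0-e^{\eta\xi}U^3$$
decays exponentially as $|\xi|\to\infty$, with all its derivatives. The Fourier coefficients in time satisfy $(in\omega-A)w_n=h_n$.

For $n\ne\pm1$, the symbol $in\omega-\hat A(k)$ is bounded away from zero, uniformly in $n$ and $k$. Therefore
$$\sum_{n\ne\pm1}\|w_n\|_\infty\le C\sum_n\|\hat h_n\|_{L^1}<\infty.$$
For $n=1$, the only real zero of the symbol is the double zero $k=q$. Since $w_1$ is polynomially bounded, variation of constants gives $w_1=(b_0+b_1\xi)e^{iq\xi}+o(1)$ as $\xi\to+\infty$. By (5.2), $b_1=0$. Finally, $w_1=O(e^{\eta\xi})$ on the left and $w_{-1}=\bar w_1$. Hence $w$ is bounded.

### Uniqueness

Let $U$ and $\tilde U$ be two solutions as in the theorem. Then $w=e^{\eta\xi}(U-\tilde U)$ is bounded and satisfies (3.4) for all $t\in\mathbb R$. Apply (3.6) with $\ell=\log^2R$ and let $R\to\infty$. This gives $w=0$.

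### The rolls

We work with functions satisfying $p(\varphi+\pi)=-p(\varphi)$. They contain only odd harmonics. Let
$$\mathcal L_0=\mu-(1+k_*^2\partial_\varphi^2)^2,\qquad\mathcal E(p)=\int_0^{2\pi}\Big(-\tfrac12p\mathcal L_0p+\tfrac14p^4\Big)d\varphi.$$

**Lemma 5.1.** In this class, any two nonzero critical points of $\mathcal E$ are translates of each other. Such a critical point $p$ has minimal period $2\pi$, and $\ker\mathcal E''(p)=\mathbb Rp'$.

*Proof.* We have $k_*^2=(1+3\eta^2)^3/(1+4\eta^2)^2\ge1+\eta^2$. Hence $(j^2k_*^2-1)^2\ge(8+9\eta^2)^2>\mu$ for $|j|\ge3$. So $-\mathcal L_0$ is positive on all harmonics except the first.

Suppose two critical points $p_1,p_2$ have the same first harmonic, and put $h=p_1-p_2$. Then
$$0=\langle-\mathcal L_0h,h\rangle+\int(p_1^3-p_2^3)h,$$
which forces $h=0$. Comparing with $0$, we see that a nonzero critical point has a nonzero first harmonic, and so has minimal period $2\pi$. Translate it so that this harmonic is even. Comparing with its reflection shows that it is then even.

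For $W\ge0$, the min-max principle shows that $-\mathcal L_0+W$ has at most one nonpositive eigenvalue on even functions, counted with multiplicity. The same holds on odd functions. Thus, for an even nonzero critical point $p$, the operator $-\mathcal L_0+p^2$ is nonnegative on even functions, with kernel $\mathbb Rp$. For two such points,
$$0\le\langle(-\mathcal L_0+p_1^2)p_2,p_2\rangle+\langle(-\mathcal L_0+p_2^2)p_1,p_1\rangle=-\int(p_1^2-p_2^2)^2.$$
So $p_1^2=p_2^2$, and $p_2$ lies in the kernel $\mathbb Rp_1$. Hence $p_2=\pm p_1$, and $-p_1=p_1(\cdot+\pi)$.

Finally, $\mathcal E''(p)=-\mathcal L_0+3p^2$ is strictly positive on even functions. On odd functions its kernel has dimension at most one and contains $p'$. ∎

### The wake

In this subsection, norms and inner products are taken in $\varphi$. Let $\Psi=\Phi_\xi$. Substituting $\partial_x=\partial_\xi+k_*\partial_\varphi$ in (1.1) gives
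$$\mathcal E'(\Phi)=c\Psi+\mathcal K\Psi,\tag{5.3}$$
where $\mathcal K$ has constant coefficients and only terms of orders one and three in $(\xi,\varphi)$.

For a derivative $\partial^j$ of odd order, $\Psi\partial^j\Psi$ is a divergence. So $\langle\mathcal K\Psi,\Psi\rangle=\frac d{d\xi}\mathcal Q$, where $\mathcal Q(\xi)$ is a quadratic form in derivatives of $\Psi$ of order at most two. Hence
$$\frac d{d\xi}\big(\mathcal E(\Phi)-\mathcal Q\big)=c\|\Psi\|^2.$$
The function $\mathcal E(\Phi)-\mathcal Q$ is bounded and tends to $0$ at $+\infty$. Since $\Psi\not\equiv0$, its limit $\mathcal E_-$ at $-\infty$ is negative, and
$$J(\xi):=c\int_{-\infty}^\xi\|\Psi\|^2=\mathcal E(\Phi)-\mathcal Q-\mathcal E_-.$$

Put $\delta(\xi)=J(\xi+1)-J(\xi-1)$. The function $U_t=-c\Psi$ solves the linearized equation, so (P2) gives
$$\sup_\varphi|\partial^j\Psi(\xi,\varphi)|^2\le C_j\,\delta(\xi).\tag{5.4}$$
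By (5.3) and (5.4), every $C^\infty$ limit point of $\Phi(\xi,\cdot)$ as $\xi\to-\infty$ is a critical point of energy $\mathcal E_-<0$. By Lemma 5.1, $\Phi(\xi,\cdot)$ approaches the circle of nonzero critical points.

We conclude with a Łojasiewicz argument. For very negative $\xi$, write $\Phi=p+h$, where $p$ is the $L^2$-nearest point of the circle. Then $h\perp p'$, and $h$ is small in $H^4$. By Lemma 5.1, $\|h\|_{H^4}\le C\|\mathcal E'(\Phi)\|$. Therefore
$$|\mathcal E(\Phi)-\mathcal E_-|\le C\|h\|_{H^4}^2\le C\delta(\xi).$$
Also $|\mathcal Q|\le C\delta(\xi)$. It follows that $J(\xi-1)\le J(\xi)\le C\delta(\xi)$, that is,
$$J(\xi-1)\le\tfrac C{1+C}J(\xi+1).$$
So $J$ decays exponentially at $-\infty$. By (5.4), so does $\Psi$, and $\Phi(\xi,\cdot)$ converges exponentially to a single point of the circle. This proves Theorem 1. ∎

## 6. Convergence: proof of Theorem 2

All constants in this section are uniform on bounded subsets of $\mathcal X_{e_1}$. This gives the uniformity in $e$, since the rotations of a bounded subset of $\mathcal X$ form such a set.

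### Step 1: the amplitude

By (2.7), Proposition 4.1 applies to $v$ with $L=1$. Put $Y=e^{-i\theta}v$ and $F=-e^{-i\theta}u^2v$, so that
$$Y_t=(\mathcal B+\mathcal B')Y+F.$$
Parts (a) and (c) give, for $t\ge0$,
$$\|v\|\prec\langle t\rangle^{-\nu},\quad\|v\|_{L^1}\prec\langle t\rangle^{-1/2},\quad\int|\xi F|\prec\langle t\rangle^{-3/2},\quad\int|z||\xi F|\prec\langle t\rangle^{-1}.\tag{6.1}$$

Let $a(t)=\int\xi Y\,dz$. Every term of $\mathcal B+\mathcal B'$ has order at least two, so $a'(t)=\int\xi F$. Hence $a=\lim a(t)$ exists, and
$$|a(t)-a|\prec\langle t\rangle^{-1/2}.\tag{6.2}$$

For fixed $t$, Lemma 2.2 applied to differences shows that $a(t)$ is Lipschitz in $v(0)$ for the norm $\|\langle z\rangle^3\cdot\|$. If $u_0\in\mathcal X$, then $u(t)\in\mathcal X$ by (P1), so $a(t)$ is also continuous in $e$. Since (6.2) is uniform on bounded sets, the continuity statements follow.

### Step 2: the diffusive profile

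Let $b(\zeta)=D_1\zeta_1^2+D_2|\zeta'|^2$, and define $P$ by $\hat P=-2ia\zeta_1e^{-tb}$. Explicitly,
$$2P(t,z)=\Gamma a\,t^{-2\nu}\,\xi\exp\Big(-\frac{\xi^2}{4D_1t}-\frac{|y|^2}{4D_2t}\Big).$$
Put $v^{\rm out}=1_{\xi>0}\operatorname{Re}(2Pe^{i\theta})$. We claim that
$$\Big(\frac1t\int_{t/2}^t\|v-v^{\rm out}\|^2\,ds\Big)^{1/2}\prec t^{-\nu-1/12}.\tag{6.3}$$

A subscript $o$ denotes the odd part in $\xi$. For any function $G$,
$$\hat G_o(\zeta)=-i\int\sin(\zeta_1\xi)e^{-i\zeta'\cdot y}G\,dz=-i\zeta_1\int\xi G+O\Big(|\zeta|^2\int|z||\xi G|\Big).$$
For $|\zeta|\le1$, set $H=\hat Y_o+i\zeta_1a(t)e^{-tb}$. Then $H(0)=O(|\zeta|^2)$, and
$$H_t+bH=i\zeta_1a'(t)(e^{-tb}-1)+O\Big(|\zeta|^2\int|z||\xi F|+|\zeta|^3\|v\|_{L^1}\Big).$$
We have $\operatorname{Re}b\ge0$ and $|e^{-tb}-1|\le Ct|\zeta|^2$. So (6.1) gives $|H|\prec|\zeta|^2+|\zeta|^3t^{1/2}$.

The envelope $Z=Z[v]$ satisfies $\hat Z=(2+\zeta_1/q)\hat Y$. Together with (6.1) and (6.2), this yields
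$$|\hat Z_o-\hat P|\prec|\zeta|t^{-1/2}+|\zeta|^2+|\zeta|^3t^{1/2}\qquad(|\zeta|\le1,\ t\ge1).$$

Consider times in $[t/2,t]$. The frequencies $|\zeta|\le t^{-5/12}$ contribute to $\|Z_o-P\|$ an amount
$$\prec t^{-3/4-5d/24}\le t^{-\nu-1/12}.$$
On the remaining frequencies, $\hat P$ is negligible. Moreover, (2.4) and (2.6) give
$$\frac1t\int_{t/2}^t\|\nabla Z\|^2\,ds\le\frac Ct\|v(t/2)\|^2\prec t^{-2\nu-1}.\tag{6.4}$$
So the mean square of the high-frequency part of $Z_o$ is $\prec t^{5/6}t^{-2\nu-1}$. Thus $Z_o-P$ obeys the bound in (6.3).

Next we bound $Z$ on $\{\xi<0\}$. With $\ell=t^\epsilon$,
$$\|Z\|_{L^2(\xi<0)}\le\|Z\|_{L^2(\xi<-\ell)}+\ell\|Z_\xi\|.$$
The first term is negligible, by (P2) and $\|v\|^2_{L^2(\xi<1-\ell)}\le Ce^{-\eta\ell}\|v\|_{L^1}$. The second is controlled by (6.4).

Finally, $v=\operatorname{Re}(e^{i\theta}Z)$ and $Z(\xi,y)=2Z_o(\xi,y)+Z(-\xi,y)$. Hence
$$|v-v^{\rm out}|\le2|Z_o-P|+|Z(-|\xi|,y)|,$$
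and (6.3) follows.

### Step 3: matching

Fix a large $t$ and freeze $\beta=\Gamma at^{-2\nu}$, so that $|\beta|\le1$. Regard $U_\beta$ as a solution on $\mathbb R^d$ that does not depend on $y$. Theorem 1 gives
$$\big|e^{\eta\xi}U_\beta-\xi_+\operatorname{Re}(\beta e^{i\theta})\big|\le C|\beta|\big(1+|\log|\beta||\big)\le Ct^{-2\nu}\log t.\tag{6.5}$$
For $\beta=0$ the left side vanishes. By (2.7) and (6.5), $w=v-e^{\eta\xi}U_\beta$ satisfies (3.4) with $K$ and $M$ independent of $t$.

Take $R=t^{1/2-1/66}$, and centre $[\,\cdot\,]_R$ at time $t$. By (6.3) and $2\nu+1\le7/2$,
$$[v-v^{\rm out}]_R\prec R^{-2\nu}t^{1/2-\nu-1/12}=Rt^{-2\nu}(\sqrt t/R)^{2\nu+1}t^{-1/12}\le Rt^{-2\nu-1/33}.$$
The explicit formula for $P$ gives
$$[v^{\rm out}-\xi_+\operatorname{Re}(\beta e^{i\theta})]_R\le CRt^{-2\nu}\cdot R^2/t=CRt^{-2\nu-1/33}.$$
Combining these with (6.5), we get $[w]_R\prec Rt^{-2\nu-1/33}$.

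Apply (3.6) with $\ell=t^\epsilon$ and $\alpha=1-\epsilon$:
$$|w(t,\xi,0)|\prec\langle\xi\rangle^{2\nu}t^{-2\nu-1/33}\qquad(|\xi|\le t^{1/4}).$$
Put $r=ct+\xi$. Since $e^{-\eta\xi}t^{-2\nu}=e^{-\eta(r-m(t))}$, this gives
$$|u(t,re)-U_\beta(t,r)|\prec t^{-1/33}\langle r-m(t)\rangle^{2\nu}e^{-\eta(r-m(t))}.$$
In the range of (1.2), the right side is $\prec t^{-1/33+1/70}$, and $\frac1{33}-\frac1{70}>\frac1{70}$. For $\xi\ge t^{1/4}$, both $u$ and $U_\beta$ are negligible. This proves Theorem 2. ∎

## 7. Nonvanishing of the amplitude: proof of Theorem 3

A perturbation placed far ahead of the front changes $a$ by an amount that we can compute. We take $e=e_1$ and drop it from the notation.

**Lemma 7.1.** Fix $N\ge0$, and let $u_0$ range over a bounded subset of $\mathcal X_e$. Suppose the functions $w_L$ satisfy
$$\|e^{-\eta\xi}w_L\|_\infty\le C,\qquad\big\|\langle(z-Le)/\sqrt L\rangle^nw_L\big\|_{L^1\cap L^\infty}\le C_n\quad\text{for all }n.$$
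Then, as $L\to\infty$,
$$a(u_0+L^{-N}e^{-\eta\xi}w_L)-a(u_0)=L^{1-N}\Big(\int e^{-iq\xi}w_L\,dz+O(L^{-1/3})\Big).$$

*Proof.* Both solutions satisfy (2.7) with $K$ independent of $L$. Let $w$ be $L^N$ times their weighted difference. Then $w(0)=w_L$, and (3.4) holds with $M=CL^N$. As in Step 1 above, $L^N$ times the left side equals
$$\int\xi e^{-iq\xi}w_L\,dz-\int_0^\infty\!\!\int\xi e^{-i\theta}Vw\,dz\,dt.$$
The first term is $L\int e^{-iq\xi}w_L+O(L^{1/2})$. We show that the second is $O(L^{2/3})$.

Let $T=L^{7/4}$. For $t\le2T$, Lemma 2.2 gives $\|\langle(z-Le)/\sqrt T\rangle^nw\|\le C_n$. Now $L/\sqrt T=L^{1/8}$, and $V$ is exponentially small in $L$ on $B_{L/2}(Le)$. So for $t\le2T$, the function $\langle\xi\rangle Vw$ is smaller than every power of $1/L$ in $L^1\cap L^2$.

Since $\int e^{-2T\sigma(k)}dk\le CT^{-d/2}$ and $\|w_L\|_{L^1}\le C$, Duhamel's formula gives $\|w(T)\|\le CT^{-d/4}$. Proposition 4.1 therefore applies to $T^{d/4}w(T+t)$.

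For $t\ge T$ we have $\Lambda=t+L^2\le2L^{1/4}t$. Part (c) of the proposition then gives
$$\int|\xi Vw|(T+t,z)\,dz\prec T^{-d/4}L^{9\nu/4}\Lambda^{-3/2}.$$
The integral over $t\ge T$ is $O(L^{(d+1)/8+\epsilon})$ for every $\epsilon>0$. Since $d\le3$, this is $O(L^{2/3})$. ∎

From now on write $\kappa=\eta-iq$.

**Proof of (a).** Openness follows from continuity. For density we add a distant ring. Choose a real $h\in C_c^\infty(-1,1)$ with $\hat h(q)\ne0$, and put
$$\psi_L(x)=L^{-(d-1)/2}e^{-\eta|x|}h(|x|-L),\qquad w_L=e^{\eta x\cdot e}\psi_L.$$
For $x=\varrho e'$ with $|e'|=1$, we have $|x|-x\cdot e=\varrho|e'-e|^2/2$. Hence $w_L$ satisfies the hypotheses of Lemma 7.1. Laplace's method gives
$$\int_{S^{d-1}}e^{\kappa\varrho\,e'\cdot e}\,de'=e^{\kappa\varrho}\Big(\frac{2\pi}{\kappa\varrho}\Big)^{(d-1)/2}(1+o(1))\qquad(\varrho\to\infty).$$
Consequently
$$\Big|\int e^{-iqx\cdot e}w_L\,dx\Big|\to c_1:=(2\pi/|\kappa|)^{(d-1)/2}|\hat h(q)|>0.$$
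By Lemma 7.1,
$$|a(u_0+L^{-N}\psi_L,e)-a(u_0,e)|=L^{1-N}(c_1+o(1)),$$
uniformly in $e$ if $u_0\in\mathcal X$.

Given a neighbourhood of $u_0$, fix $N\ge2$ so large that it contains $u_0+L^{-N}\psi_L$ for all large $L$. If $L$ is large and $a(u_0+L^{-N}\psi_L,e)=0$, then
$$0<|a(u_0,e)|\le2c_1L^{1-N}.\tag{7.1}$$
For fixed $e$, (7.1) fails once $L$ is large. This proves density.

For $u_0\in\mathcal X$, the measure of the set of directions satisfying (7.1) tends to zero as $L\to\infty$. So, for each $j$, the data for which $\{e:a(u_0,e)=0\}$ has measure less than $1/j$ form a dense set. This set is also open, because $u_0\mapsto a(u_0,\cdot)$ is continuous into $C(S^{d-1})$. Baire's theorem completes the proof.

**Proof of (b).** Let $L=\eta^{-1}\log(1/\delta)$. Apply Lemma 7.1 with $u_0=0$, $N=0$ and $w_L(z)=(e^{\eta\xi}\phi)(z-Le)$. This gives
$$a\big(\delta\phi(\cdot-Le)\big)=Le^{-iqL}\big(\tilde\phi(e)+O(L^{-1/3})\big).$$
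Since $\|v(t)\|_{L^1}\to0$, the definition of $a$ gives $a(u_0(\cdot-Le))=e^{\kappa L}a(u_0)$ for every $u_0$. Hence $a(\delta\phi)=\delta L\big(\tilde\phi(e)+O(L^{-1/3})\big)$.

**Proof of (c).** In polar coordinates, let $\phi=\operatorname{Re}(f(\varrho)e^{in\vartheta})$ with $f\in C_c^\infty((1,2);\mathbb C)$. For $e=(\cos\vartheta,\sin\vartheta)$,
$$\tilde\phi(e)=\pi e^{in\vartheta}\int fI_n(\kappa\varrho)\varrho\,d\varrho+\pi e^{-in\vartheta}\int\bar fI_n(\kappa\varrho)\varrho\,d\varrho,$$
where $I_n$ is the modified Bessel function. The functions $I_n(\kappa\varrho)$ and $I_n(\bar\kappa\varrho)$ are linearly independent, since they solve Bessel's equation with different parameters $\kappa^2\ne\bar\kappa^2$. So we can choose $f$ with $\tilde\phi(e)=e^{in\vartheta}$. By (b), $\delta\phi$ has the required property for small $\delta$. By continuity, so do all nearby data.

**Proof of (d).** The map $a(\cdot,e)$ is odd and continuous, with values in $\mathbb C$. By the Borsuk–Ulam theorem, it vanishes somewhere on the unit sphere of any three-dimensional subspace of $C_c^\infty$. ∎
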